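\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\renewcommand{\H}{\mathrm{H}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\hd}{hd}
\DeclareMathOperator{\cd}{cd}

\title{Homological dimension and regular maps}
\author{Claude}
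\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that homological and cohomological dimension, when finite, are monotone under regular maps of groups. The proof attaches to a regular map an \'etale correspondence whose bimodule is free on both sides, although one of the two actions need not be proper. In top dimension we obtain rigidity: a group of homological dimension $n$ which maps regularly to a Poincar\'e duality group of dimension $n$ is quasi-isometric to it. The same holds for contractible homogeneous manifolds of equal dimension. We also construct a regular map between two hyperbolic groups for which no coarse embedding exists.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the existence of regular maps between groups. A map of finitely generated groups is \emph{regular} if it is Lipschitz and its fibres have uniformly bounded cardinality. Subgroup inclusions and coarse embeddings are regular, as are the orbit maps of Whyte's translation-like actions \cite{Why99}. The problem of deciding when a regular map exists was taken up by Benjamini, Schramm and Tim\'ar \cite{BST12}. The main known obstructions are growth, asymptotic dimension and the separation profile \cite{BST12}, the Poincar\'e profiles \cite{HMT20, HMT22} and, for amenable groups, the isoperimetric profile \cite{DKLMT22}. For nilpotent groups of equal growth there is a further obstruction from asymptotic cones \cite{CP19}.

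For coarse embeddings, algebraic topology supplies two more. The first is the monotonicity of homological and cohomological dimension, due to Shalom \cite{Sha04} and Sauer \cite{Sau06} and recovered through groupoids by Li \cite{Li18}. The second is the packing theorem, by which a coarse embedding between Poincar\'e duality groups of the same dimension is a quasi-isometry (see \cite{FS96, KK05}). A regular map may bring distant points together, and the proofs of these results do not allow for this. To our knowledge it has remained open whether either obstruction applies to regular maps. For instance, none of the invariants in the previous paragraph excludes a regular map from $\Z^3$ to the Heisenberg group, from $\Hy^3$ to $\mathrm{Sol}$, or from $\Hy^4$ to the complex hyperbolic plane. We show that both obstructions apply. Below, $\hd_R$ and $\cd_R$ denote homological and cohomological dimension over a non-zero commutative unital ring $R$.

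\begin{thmx}[Theorem \ref{monotone}]\label{A}
Let $\Gamma \to \Lambda$ be a regular map of countable groups. Then
\[ \hd_R \Gamma \leq \hd_R \Lambda \qquad \text{and} \qquad \cd_R \Gamma \leq \cd_R \Lambda, \]
each provided that its left hand side is finite. This proviso is not needed if $\Gamma$ is amenable and $\Q \subseteq R$.
\end{thmx}

Some proviso is necessary, as a finite group maps regularly to the trivial group. Our method comes from Miller's construction of maps in homology from \'etale correspondences \cite{Mil23}, in which resolutions are transported by the bimodule of a correspondence. Miller proves that the module of an \'etale action is flat as soon as the action is \emph{basic}, even if its orbit space is not Hausdorff \cite[Proposition 2.8]{Mil23}. This is the generality that regular maps require. Gromov's coupling construction \cite{Gro93} turns a regular map into a correspondence whose left action is basic but in general not proper. We show that its bimodule is free over both groups. A closer look at the induced map in top degree then gives our main result.

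\begin{thmx}[Corollary \ref{duality}]\label{B}
Let $\Lambda$ be a Poincar\'e duality group of dimension $n$ over $R$, and let $\Gamma$ be a countable group with $\hd_R \Gamma < \infty$ which admits a regular map to $\Lambda$. Then either $\hd_R \Gamma < n$, or $\Gamma$ is finitely generated and quasi-isometric to $\Lambda$.
\end{thmx}

For a subgroup inclusion this reduces to the homological form of Strebel's theorem \cite{Str77}. In contrast to the packing theorem, the given map need not be a quasi-isometry, as $k \mapsto |k|$ on $\Z$ shows. The quasi-isometry is a limit of translates of the given map. In this respect Theorem \ref{B} is a large scale counterpart of the work of Bonk and Kleiner on weak tangents of regular maps into $\R^n$ \cite{BK02}. The argument adapts to spaces which have no lattices.

\begin{thmx}[Theorem \ref{manifolds}]\label{C}
Let $Y$ and $Y'$ be contractible Riemannian manifolds of the same dimension with cocompact isometry groups. Then there is a regular map $Y \to Y'$ if and only if $Y$ and $Y'$ are quasi-isometric.
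\end{thmx}

This applies to the quotient of any connected Lie group by a maximal compact subgroup. It excludes the three maps mentioned above, and it decides the existence of regular maps for all pairs of aspherical Thurston geometries (Example \ref{thurston}).

One might hope to deduce these theorems from the earlier ones by replacing a regular map with a coarse embedding between the same groups. This cannot be done in general. We know of no earlier pair of finitely presented groups with the following property.

\begin{thmx}[Corollary \ref{separating}]\label{D}
There are hyperbolic groups $\Gamma$ and $\Lambda$ of cohomological dimension $2$ such that $\Gamma$ admits a regular map to $\Lambda$ but no coarse embedding into $\Lambda$.
\end{thmx}

\section{The bimodule of a regular map}

For a second countable, totally disconnected, locally compact Hausdorff space $Z$, let $R[Z]$ be the $R$-module of compactly supported locally constant functions $Z \to R$. Suppose that $Z$ is compact and non-empty. Its topology is generated by a refining sequence of finite clopen partitions which starts with $\{Z\}$. It follows that $R[Z]$ has an $R$-basis containing the constant function $1$, and that $M \otimes_R R[Z]$ is the module of locally constant functions $Z \to M$ for any $R$-module $M$. By a $\Gamma$-module we mean a module over the group ring $R[\Gamma]$.

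\begin{defn}[Regular map]
A map $f \colon \Gamma \to \Lambda$ of countable groups is \emph{regular} if its fibres have uniformly bounded cardinality and the set
\[ S_g = \{ f(h)^{-1} f(hg) \mid h \in \Gamma \} \]
is finite for each $g \in \Gamma$. It is a \emph{coarse embedding} if moreover each $\lambda \in \Lambda$ lies in $S_g$ for only finitely many $g$. A coarse embedding is a \emph{coarse equivalence} if $f(\Gamma) E = \Lambda$ for some finite $E \subseteq \Lambda$.
\end{defn}

If $\Lambda$ is finitely generated and $f$ is a coarse equivalence, then $\Gamma$ is finitely generated and $f$ is a quasi-isometry.

Fix a regular map $f \colon \Gamma \to \Lambda$ whose fibres have at most $m$ elements. Set $A = \Lambda \times \{1, \dots, m\}$, with $\Lambda$ acting by left multiplication on the first factor. For a map $\omega \colon \Gamma \to A$, write $\bar\omega \colon \Gamma \to \Lambda$ for its first component. Choose an injective map $\tilde f \colon \Gamma \to A$ with first component $f$. The product space $A^\Gamma$ carries commuting actions of $\Gamma$ on the left and $\Lambda$ on the right, given by
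\[ (g \omega \lambda)(h) = \lambda^{-1} \omega(g^{-1} h). \]

\begin{defn}[Limit space]
A \emph{limit space} of $f$ is a non-empty closed subset $\Omega$ of $\overline{\Gamma \tilde f \Lambda} \subseteq A^\Gamma$ which is invariant under both actions. It is \emph{minimal} if it contains no smaller limit space.
\end{defn}

Let $\Omega$ be a limit space. Every $\omega \in \Omega$ is injective and satisfies $\bar\omega(h)^{-1} \bar\omega(hg) \in S_g$ for all $g,h \in \Gamma$, because these conditions are closed and invariant. The sets
\[ U_a = \{ \omega \in \Omega \mid \omega(1) = a \} \quad (a \in A), \qquad X = \{ \omega \in \Omega \mid \bar\omega(1) = 1 \} \]
are therefore compact and open, and $\Omega = \bigsqcup_{a} U_a = \bigsqcup_{\lambda} X \lambda$. We identify $X$ with the $\Gamma$-space $\Omega/\Lambda$. Every limit space inside $\Omega$ meets the compact set $X$, so minimal limit spaces exist by Zorn's Lemma. A minimal limit space is covered by the translates $gO\lambda$ of any non-empty open subset $O$.

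In the language of \cite{Mil23}, $\Omega$ is a proper \'etale correspondence from the ample groupoid $\Gamma \ltimes X$ to $\Lambda$. Its bimodule is $R[\Omega]$, with $(g \xi \lambda)(\omega) = \xi(g^{-1} \omega \lambda^{-1})$. Since $g\omega \in U_a$ means that $\omega(g^{-1}) = a$, injectivity of $\omega$ gives
\begin{equation}\label{disjoint}
 g U_a \cap U_a = \emptyset \qquad \text{for all } a \in A \text{ and } g \in \Gamma \setminus \{1\}.
\end{equation}
Thus the left action is basic. The next proposition sharpens Miller's flatness result in this situation, which will let us treat cohomology as well as homology.

\begin{prop}\label{free}
Let $\Omega$ be a limit space of a regular map $\Gamma \to \Lambda$. Then $R[\Omega]$ is free as a left $\Gamma$-module and as a right $\Lambda$-module, and $R[\Omega] \otimes_\Lambda R \cong R[X]$ as $\Gamma$-modules.
\begin{proof}
We have $R[\Omega] \cong R[X] \otimes_R R[\Lambda]$ as $\Lambda$-modules. This gives freeness over $\Lambda$, and shows that summation along $\Lambda$-orbits induces the stated isomorphism.

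Enumerate the sets $U_a$ as $U_1, U_2, \dots$ and put
\[ V_0 = \emptyset, \qquad V_k = \Gamma U_1 \cup \dots \cup \Gamma U_k, \qquad Z_k = U_k \setminus V_{k-1}. \]
The sets $V_k$ are open and $\Gamma$-invariant, and $Z_k$ is compact. By \eqref{disjoint}, the sets $g Z_k = g U_k \setminus V_{k-1}$ partition $V_k \setminus V_{k-1}$ into relatively open sets. Restriction of functions therefore gives an exact sequence of $\Gamma$-modules
\begin{equation}\label{filtration}
 0 \to R[V_{k-1}] \to R[V_k] \to R[\Gamma] \otimes_R R[Z_k] \to 0.
\end{equation}
The last term is free, so the sequence splits. Hence $R[\Omega] = \bigcup_k R[V_k]$ is isomorphic to the free module $\bigoplus_k R[\Gamma] \otimes_R R[Z_k]$.
\end{proof}
\end{prop}

We can now transport resolutions along $\Omega$, as in \cite[Lemma 2.19 and Theorem 3.5]{Mil23}.

\begin{lem}[Shapiro's Lemma for regular maps]\label{shapiro}
The $\Gamma$-module $R[X]$ has projective dimension at most $\cd_R \Lambda$, and for each right $\Gamma$-module $M$ we have
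\[ \Tor^\Gamma_*(M, R[X]) \cong \H_*(\Lambda; M \otimes_\Gamma R[\Omega]). \]
\begin{proof}
Let $P_\bullet \to R$ be a projective resolution over $\Lambda$. Freeness of $R[\Omega]$ over $\Lambda$ makes $R[\Omega] \otimes_\Lambda P_\bullet$ a resolution of $R[X]$, and freeness over $\Gamma$ makes its terms projective. This proves the first claim. Both sides of the second are the homology of $M \otimes_\Gamma R[\Omega] \otimes_\Lambda P_\bullet$.
\end{proof}
\end{lem}

The passage from $R[X]$ to the trivial module is the same as for coarse embeddings \cite{Sha04, Sau06}.

\begin{thm}\label{monotone}
Let $\Omega$ be a limit space of a regular map $\Gamma \to \Lambda$ of countable groups.
\begin{enumerate}
\item If $n = \hd_R \Gamma$ is finite, then for each right $\Gamma$-module $M$ there is an injection
\[ \H_n(\Gamma; M) \to \H_n(\Lambda; M \otimes_\Gamma R[\Omega]). \]
In particular $\hd_R \Gamma \leq \hd_R \Lambda$.
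\item If $\cd_R \Gamma$ is finite, then $\cd_R \Gamma \leq \cd_R \Lambda$.
\item If $\Gamma$ is amenable and $\Q \subseteq R$, then both inequalities hold with no finiteness assumption.
\end{enumerate}
\begin{proof}
The constant functions give an exact sequence $0 \to R \to R[X] \to Q \to 0$ of $\Gamma$-modules with $Q$ free over $R$. For a right module $M$ and a left module $M'$ we thus have
\begin{align*}
\Tor^\Gamma_*(M,Q) & \cong \H_*(\Gamma; M \otimes_R Q), \\
\Ext_\Gamma^*(Q,M') & \cong \H^*(\Gamma; \Hom_R(Q,M')),
\end{align*}
see \cite[III.2]{Bro82}. If $n = \hd_R \Gamma$, then $\Tor^\Gamma_{n+1}(M,Q) = 0$, so $\H_n(\Gamma;M)$ injects into $\Tor_n^\Gamma(M,R[X])$. If $n = \cd_R \Gamma$, then $\Ext_\Gamma^{n+1}(Q,M') = 0$, so $\Ext^n_\Gamma(R[X],M')$ surjects onto $\H^n(\Gamma;M')$. Now (1) and (2) follow from Lemma \ref{shapiro}.

If $\Gamma$ is amenable, then $X$ has an invariant probability measure. Integration followed by a $\Q$-linear retraction $\R \to \Q$ splits the inclusion $\Q \to \Q[X]$ equivariantly. For $\Q \subseteq R$ the trivial module is therefore a direct summand of $R[X]$, and (3) follows from Lemma \ref{shapiro}.
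\end{proof}
\end{thm}

\begin{example}[Mapping class groups and outer automorphism groups]
For $k \geq 2$, the virtual cohomological dimension of $\mathrm{Out}(F_k)$ is $2k-3$ \cite{CV86}, and that of the mapping class group of a closed orientable surface of genus $k$ is $4k-5$ \cite{Har86}. The existence of a regular map is unaffected by passing to finite index subgroups. Within each of these families there is thus no regular map which lowers $k$.
\end{example}

\begin{example}[A soluble group]
Let $\Gamma = \Z[1/6] \rtimes \Z$, where the generator acts by multiplication by $2/3$. This group has asymptotic dimension at most $2$, but its cohomological dimension is $3$ by the classification in \cite{Gil79}. It therefore has no regular map to $F_2 \times F_2$, nor to any other group of cohomological dimension $2$.
\end{example}

\section{Regular maps in top dimension}

To use Theorem \ref{monotone} when the dimensions agree, we view elements of $M \otimes_\Gamma R[\Omega]$ as functions on $\Omega$. We use the evaluation maps from the proof of \cite[Proposition 2.8]{Mil23}. For $s = \sum_i m_i \otimes \xi_i$, define $\hat s \colon \Omega \to M$ by
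\begin{equation}\label{evaluation}
 \hat s(\omega) = \sum_i \sum_{g \in \Gamma} \xi_i(g\omega) \, m_i g.
\end{equation}
The sum is finite by \eqref{disjoint}, and it is balanced over $\Gamma$, so it depends only on $s$. For $g \in \Gamma$ and $\lambda \in \Lambda$ we have
\begin{equation}\label{equivariance}
 \hat s(g \omega) = \hat s(\omega) g^{-1}, \qquad \widehat{s\lambda}(\omega) = \hat s(\omega \lambda^{-1}).
\end{equation}

\begin{lem}\label{faithful}
If $s \in M \otimes_\Gamma R[\Omega]$ is non-zero, then so is $\hat s$.
\begin{proof}
The sequences \eqref{filtration} split, so the modules $M \otimes_\Gamma R[V_k]$ filter $M \otimes_\Gamma R[\Omega]$ with quotients $M \otimes_R R[Z_k]$. Take the least $k$ with $s \in M \otimes_\Gamma R[V_k]$. The image of $s$ in $M \otimes_R R[Z_k]$ is non-zero, and as a function on $Z_k$ it is the restriction of $\hat s$.
\end{proof}
\end{lem}

When $\Gamma$ does not act properly, $\hat s$ may be discontinuous. The next lemma provides an open set on which this does not happen.

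\begin{lem}\label{window}
For each compact open set $K \subseteq \Omega$ there are a non-empty open set $O \subseteq \Omega$ and a finite set $F \subseteq \Gamma$ such that
\[ \{ g \in \Gamma \mid g\omega \in K \} = F \qquad \text{for every } \omega \in O. \]
\begin{proof}
Finitely many of the sets $U_a$ cover $K$. By \eqref{disjoint}, the cardinality of $\{ g \mid g\omega \in K\}$ is therefore bounded independently of $\omega$. Let $F$ be such a set of maximal cardinality, and take $O = \{ \omega \in \Omega \mid F\omega \subseteq K \}$.
\end{proof}
\end{lem}

\begin{prop}\label{cocompact}
Let $\Omega$ be a minimal limit space, and suppose that $\Omega = \Gamma K$ for a compact open set $K$. Then $\bar\omega$ is a coarse equivalence for every $\omega \in \Omega$.
\begin{proof}
The map $\bar\omega$ is regular. Suppose that it is not a coarse embedding. Then there are $\lambda \in \Lambda$, elements $h_i \in \Gamma$ and pairwise distinct $g_i \in \Gamma$ with $\bar\omega(h_i)^{-1} \bar\omega(h_i g_i^{-1}) = \lambda$. The translates $\omega_i = h_i^{-1} \, \omega \, \bar\omega(h_i)$ satisfy $\omega_i \in X$ and $g_i \omega_i \in X\lambda^{-1}$. After passing to a subsequence we have
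\[ \omega_i \to \omega', \qquad g_i \omega_i \to \omega''. \]
Take $O$ and $F$ from Lemma \ref{window}. By minimality $g \omega' \mu \in O$ for some $g \in \Gamma$ and $\mu \in \Lambda$. Replacing $\omega_i$ by $g \omega_i \mu$ and $g_i$ by $g_i g^{-1}$, we may assume that $\omega' \in O$. Choose $h \in \Gamma$ with $h \omega'' \in K$. For large $i$ we then have $\omega_i \in O$ and $h g_i \omega_i \in K$, so $h g_i \in F$. This is impossible as $F$ is finite.

Finally, the set $E = \{ \bar\eta(1) \mid \eta \in K \}$ is finite. For each $\lambda \in \Lambda$ there is $g \in \Gamma$ with $g \omega \lambda \in K$, and then $\lambda^{-1} \bar\omega(g^{-1}) \in E$. Hence $\Lambda = \bar\omega(\Gamma) E^{-1}$.
\end{proof}
\end{prop}

Recall that $\Lambda$ is of \emph{type FP} over $R$ if $R$ has a finite length resolution by finitely generated projective $\Lambda$-modules. Such a group is finitely generated. It is a \emph{Poincar\'e duality group} of dimension $n$ if in addition $\H^k(\Lambda; R[\Lambda])$ is isomorphic to $R$ as an $R$-module for $k = n$ and vanishes otherwise. In that case $\hd_R \Lambda = \cd_R \Lambda = n$. The basic examples are the fundamental groups of closed aspherical $n$-manifolds.

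\begin{thm}\label{rigidity}
Let $\Lambda$ be of type FP over $R$ with $\cd_R \Lambda = n$, and suppose that $D = \H^n(\Lambda; R[\Lambda])$ is finitely generated over $R$. Let $f \colon \Gamma \to \Lambda$ be a regular map with $\hd_R \Gamma = n$, and let $\Omega$ be a minimal limit space of $f$. Then $\bar\omega$ is a coarse equivalence for every $\omega \in \Omega$.
\begin{proof}
Choose $M$ with $\H_n(\Gamma;M) \neq 0$ and set $N = M \otimes_\Gamma R[\Omega]$. By Theorem \ref{monotone} we have $\H_n(\Lambda;N) \neq 0$. Let $P_\bullet \to R$ be a resolution of length $n$ by finitely generated projective $\Lambda$-modules, with duals $P_k^* = \Hom_\Lambda(P_k, R[\Lambda])$. Then $N \otimes_\Lambda P_k \cong \Hom_\Lambda(P_k^*,N)$, and $D$ is the cokernel of $P_{n-1}^* \to P_n^*$. Therefore
\[ \H_n(\Lambda;N) = \ker(N \otimes_\Lambda P_n \to N \otimes_\Lambda P_{n-1}) \cong \Hom_\Lambda(D,N). \]
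It follows that $N$ has a non-zero $\Lambda$-submodule $N_0$ which is finitely generated over $R$. We may thus choose a single compact open set $K \subseteq \Omega$ such that each element of $N_0$ is a sum of tensors $m_i \otimes \xi_i$ with $\xi_i$ supported in $K$.

Take $O$ and $F$ from Lemma \ref{window}. For $s \in N_0$ and $\omega \in O$, only the elements $g \in F$ contribute to \eqref{evaluation}, so $\hat s$ is locally constant on $O$. Since $N_0$ is $\Lambda$-invariant, \eqref{equivariance} shows that $\hat s$ is locally constant on every translate $gO\lambda$. These translates cover $\Omega$. The set
\[ \{ \omega \in \Omega \mid \hat s(\omega) = 0 \text{ for all } s \in N_0 \} \]
is therefore closed. It is invariant by \eqref{equivariance}, and it is not all of $\Omega$ by Lemma \ref{faithful}, so it is empty by minimality. But $\hat s(\omega) \neq 0$ forces $\Gamma\omega$ to meet $K$. Hence $\Omega = \Gamma K$, and Proposition \ref{cocompact} applies.
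\end{proof}
\end{thm}

Combining Theorems \ref{monotone} and \ref{rigidity} gives the following.

\begin{cor}\label{duality}
Let $\Lambda$ be a Poincar\'e duality group of dimension $n$ over $R$, and let $\Gamma$ be a countable group with $n \leq \hd_R \Gamma < \infty$. Then there is a regular map $\Gamma \to \Lambda$ if and only if $\Gamma$ is finitely generated and quasi-isometric to $\Lambda$.
\end{cor}

\begin{example}[Polycyclic groups]
A virtually polycyclic group of Hirsch length $n$ has a finite index subgroup which is a Poincar\'e duality group of dimension $n$. Two such groups of the same Hirsch length are therefore quasi-isometric as soon as one maps regularly to the other. In particular there is no Lipschitz injection of $\Z^3$ into the integral Heisenberg group.
\end{example}

\begin{example}[Translation-like actions]
A free action of $\Gamma$ on $\Lambda$ is \emph{translation-like} if each element of $\Gamma$ moves points by a bounded distance. Let $\Gamma$ and $\Lambda$ be as in Corollary \ref{duality}, with $\Lambda$ non-amenable. Then such an action exists if and only if the groups are quasi-isometric. Indeed, its orbits give regular maps. Conversely, quasi-isometric non-amenable groups are related by a bi-Lipschitz bijection \cite{Why99}, along which we can transport right multiplication.
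\end{example}

We turn to manifolds. Let $Y$ and $Y'$ be contractible Riemannian manifolds with cocompact isometry groups. They have bounded geometry and are \emph{uniformly contractible}: each ball contracts inside a concentric ball whose radius depends only on the original radius. A map $f \colon Y \to Y'$ is \emph{regular} if $d(f(x),f(x')) \leq c\, d(x,x') + c$ for some constant $c$, and for each $r > 0$ there is $m(r)$ such that
\begin{equation}\label{packing}
\parbox{0.8\textwidth}{the preimage of each open $r$-ball contains at most $m(r)$ points at pairwise distances greater than $1$.}
\end{equation}
The preimage is then covered by $m(r)$ closed unit balls. Quasi-isometries are regular.

The role of the functions $\hat s$ is now played by the degree, always taken modulo $2$. A continuous map $\omega$ of $n$-manifolds has a local degree along each compact, relatively open subset of a fibre $\omega^{-1}(y)$, and this is additive. If $U$ is open and bounded and $y \notin \omega(\partial U)$, then the degree along $\omega^{-1}(y) \cap U$ is unchanged by small perturbations of $\omega$ and $y$.

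\begin{thm}\label{manifolds}
Let $Y$ and $Y'$ be contractible Riemannian $n$-manifolds with cocompact isometry groups. If there is a regular map $f \colon Y \to Y'$, then $Y$ and $Y'$ are quasi-isometric.
\begin{proof}
After a bounded perturbation we may assume that $f$ is uniformly continuous. To see this, cover $Y$ by the $2$-balls about a maximal $1$-separated set, and take a Lipschitz map to the nerve, which has bounded degree. Map the vertices of the nerve to $Y'$ using $f$, and extend one skeleton at a time. Inductively, the maps on the boundaries of the $k$-simplices form a precompact family up to isometries of $Y'$. Up to isometry, each is thus within half the injectivity radius of one of finitely many maps. Fix extensions of these, and interpolate along short geodesics in a collar. The resulting extensions are equicontinuous and have uniformly bounded images.

Consider the closure, under locally uniform convergence, of the maps $\beta f \alpha$ with $\alpha$ and $\beta$ isometries. Its members are equicontinuous and satisfy \eqref{packing} with the same constants, so they are proper. Those which send a base point into a given compact set form a compact set, by the Arzel\`a--Ascoli Theorem. As before, there is a minimal non-empty closed subset $\Omega$ invariant under both isometry groups.

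\emph{Some member of $\Omega$ has degree $1$.} Fix $\omega \in \Omega$ and $r \geq 2$. The \emph{$r$-components} of a subset of $Y$ are the classes of the equivalence relation on it generated by $d(x,x') \leq r$. Triangulate $Y'$ with simplices of diameter less than $1$. The preimage of each open vertex star has at most $m(1)$ such components, and they are open and of diameter at most $m(1)(r+2)$. Let $P$ be the nerve of the cover of $Y$ by all these components, indexed by vertex and component. It is locally finite and of dimension at most $n$. Pulling back barycentric coordinates factors $\omega$ as
\[ Y \xrightarrow{\ p\ } P \xrightarrow{\ q\ } Y', \]
where $p$ is proper and $q$ is simplicial and injective on each simplex.

Send each vertex of $P$ to a point of the corresponding component. By uniform contractibility this extends to a proper map $P \to Y$ whose composite with $p$ is boundedly, hence properly, homotopic to the identity. So $p$ sends the fundamental class of $Y$ to a non-zero locally finite $n$-cycle modulo $2$. It therefore has degree $1$ over the barycentre $b$ of some $n$-simplex. The set $p^{-1}(b)$ is a union of $r$-components of $\omega^{-1}(q(b))$. Hence $\omega$ has degree $1$ along some $r$-component of some fibre.

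Each such component is covered by $m(1)$ closed unit balls. Let $r \to \infty$ along a sequence on which each distance between two centres is either bounded or tends to infinity. By additivity we obtain points $y_i$ and sets $C_i \subseteq \omega^{-1}(y_i)$ of uniformly bounded diameter, along which $\omega$ has degree $1$, and whose distance from the rest of the fibre tends to infinity. Use isometries to move the $C_i$ and the $y_i$ into fixed compact sets. Along a subsequence, the translated maps $\omega_i$ converge to some $\omega_\infty \in \Omega$ and the $y_i$ converge to some $y$. Take an open ball $U$ containing $\omega_\infty^{-1}(y)$ and all the $C_i$. For large $i$ we have $\omega_i^{-1}(y_i) \cap U = C_i$, so $\omega_\infty$ has degree $1$.

\emph{Every member of $\Omega$ is surjective.} Let $B$ be the open unit ball about a point $y_0 \in Y'$. Among the subsets of $Y$ with pairwise distances greater than $1$ which some member of $\Omega$ maps into $B$, choose $F$ of maximal cardinality. The set $O = \{ \omega \in \Omega \mid \omega(F) \subseteq B \}$ is open and non-empty, and
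\begin{equation}\label{near}
 \omega^{-1}(B) \subseteq \{ x \in Y \mid d(x,F) \leq 1 \} \qquad \text{for all } \omega \in O.
\end{equation}
The degree, computed at $y_0$, is thus locally constant on $O$. By minimality it is locally constant on $\Omega$, and then constant. It equals $1$, which implies surjectivity.

\emph{Every member of $\Omega$ is a quasi-isometry.} Suppose that $\omega \in \Omega$ sends pairs of points at distances tending to infinity to pairs at bounded distance. Translating and passing to a subsequence, we find $\omega_i \in \Omega$ and isometries $\alpha_i$ of $Y$ such that $\omega_i \to \omega'$, $\omega_i \alpha_i \to \omega''$ and $\alpha_i(x) \to \infty$ for every $x \in Y$. As in Proposition \ref{cocompact}, we may assume that $\omega' \in O$. Choose $x$ with $\omega''(x) = y_0$. For large $i$ we have $\omega_i \in O$ and $\alpha_i(x) \in \omega_i^{-1}(B)$, which contradicts \eqref{near}. So $\omega$ is a surjective coarse embedding of geodesic spaces, and hence a quasi-isometry.
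\end{proof}
\end{thm}

\begin{example}[Thurston geometries]\label{thurston}
The aspherical Thurston geometries are
\[ \R^3, \quad \mathrm{Nil}, \quad \mathrm{Sol}, \quad \Hy^3, \quad \Hy^2 \times \R, \quad \widetilde{\mathrm{SL}}_2(\R). \]
It is well known that the last two are quasi-isometric and that no other two are. Apart from this pair, there is no regular map from any of these geometries to a different one.
\end{example}

\section{Regular maps of Coxeter groups}

For a finite simplicial graph $L$, the right-angled Coxeter group $W_L$ is generated by one involution for each vertex, and the generators at adjacent vertices commute. Write $|g|$ for word length and $D(g)$ for the set of letters with which a reduced word for $g$ can begin. We use the following standard consequences of Tits's solution to the word problem (see \cite[Chapters 3 and 4]{Dav08}).
\begin{itemize}
\item Two reduced words for $g$ differ by swaps of consecutive commuting letters. Any two elements of $D(g)$ are adjacent.
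\item If $|gh| = |g|+|h|$, then $D(g) \subseteq D(gh) \subseteq D(g) \cup D(h)$.
\item If $D(g) \cap D(h) = \emptyset$, then $|g^{-1}h| = |g| + |h|$.
\item For an induced subgraph $L_0$, the map $W_{L_0} \to W_L$ is an isometric embedding. Each $g \in W_L$ has a unique \emph{$L_0$-factorisation} $g = g_0 g_1$ with $g_0 \in W_{L_0}$ and $D(g_1) \cap L_0 = \emptyset$, and it satisfies $|g| = |g_0| + |g_1|$.
\end{itemize}

A drawing of a graph with one crossing gives a homomorphism of Coxeter groups with infinite kernel. We make the fibres finite by changing the drawing each time a word passes through the crossing.

Let $K = K_{3,3}$. Draw it piecewise linearly in the plane with a single crossing, so that it meets the rectangle $[0,5] \times [-2,2]$ exactly in the segments from $(0,-1)$ to $(5,1)$ and from $(0,1)$ to $(5,-1)$. We call $\{1,2\}$ and $\{3,4\}$ the two \emph{blocks}. For $1 \leq i \leq 4$, replace the two segments by the graphs of piecewise linear functions $u_i, v_i \colon [0,5] \to (-2,2)$ with the same endpoints, subject to the following conditions.
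\begin{itemize}
\item We have $u_i < v_i$ on $[0,i)$ and $u_i > v_i$ on $(i,5]$, and $u_i(x) = x - i = -v_i(x)$ near $x = i$.
\item If $i$ and $j$ lie in different blocks, then near $x = i$ we have $u_j = u_i$ when $j$ is odd, and $v_j = v_i$ when $j$ is even.
\item If $i \neq j$ lie in the same block, then $u_j(i)$ and $v_j(i)$ are non-zero.
\end{itemize}
These conditions can be met, since near each $i \neq j$ at most one of $u_j$ and $v_j$ is prescribed. Parametrising the two arcs by the first coordinate, we obtain four maps $\varphi_i \colon K \to \R^2$.

Subdivide $K$ at the corners of the drawing outside the rectangle. Subdivide both arcs at one finite set of first coordinates, which includes $0, \dots, 5$ and those of all corners and isolated intersections of the eight graphs. The union of the four drawings is then a plane simplicial graph, and each $\varphi_i$ sends edges to edges. Take the barycentric subdivisions of both graphs, and call them $L$ and $L'$. We now have graph homomorphisms $\varphi_i \colon L \to L'$ whose images are induced subgraphs.

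Let $a_i$ and $b_i$ be the vertices of $L$ with first coordinate $i$ on the $u$-arc and the $v$-arc respectively, and let $z_i = (i,0) \in L'$. For a vertex $s$ of $L$, define
\[ i \cdot s = \begin{cases} \text{the odd member of the block not containing } i & \text{if } s = a_i, \\ \text{the even member of the block not containing } i & \text{if } s = b_i, \\ i & \text{otherwise.} \end{cases} \]
The construction has the following properties.
\begin{enumerate}
\item[(a)] No two of the eight vertices $a_i$, $b_i$ are adjacent, and no two of the $z_i$ are adjacent.
\item[(b)] We have $\varphi_i(a_i) = \varphi_i(b_i) = z_i$. If $I$ is the block of $i$, then $\varphi_i$ maps $L_i = L \setminus \{a_i,b_i\}$ isomorphically onto an induced subgraph of $L'_I = L' \setminus \{ z_j \mid j \in I \}$.
\item[(c)] The maps $\varphi_i$ and $\varphi_{i \cdot s}$ agree on $s$ and its neighbours.
\end{enumerate}

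\begin{prop}\label{twotoone}
There are $1$-Lipschitz maps $f_i \colon W_L \to W_{L'}$, for $1 \leq i \leq 4$, given on reduced words by
\[ f_i(1) = 1, \qquad f_i(s_1 s_2 \cdots s_k) = \varphi_i(s_1) \, f_{i \cdot s_1}(s_2 \cdots s_k). \]
Their fibres have at most two elements.
\begin{proof}
Let $s$ and $t$ be adjacent. By (a), one of them fixes every index, so $(i \cdot s) \cdot t = (i \cdot t) \cdot s$. By (c) we have $\varphi_i(s) \varphi_{i \cdot s}(t) = \varphi_i(s)\varphi_i(t)$, which is symmetric in $s$ and $t$. So $f_i(g)$ does not depend on the reduced word for $g$, and neither does the number of changes of index which occur in computing it. Appending a letter to a word appends a letter to its image, so $f_i$ is $1$-Lipschitz.

Let $g = g_0 g_1$ be the $L_i$-factorisation. If $g_1 = 1$, then $f_i(g) = \varphi_i(g_0)$. Otherwise (a) gives $D(g_1) = \{s\}$ with $s \in \{a_i,b_i\}$. Write $g_1 = s g_2$ and $j = i \cdot s$. Since $j \cdot s = j$ and $\varphi_j(s) = z_i$, we have
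\begin{equation}\label{recursion}
 f_i(g) = \varphi_i(g_0) \, z_i \, f_j(g_2) = \varphi_i(g_0) \, f_j(g_1).
\end{equation}
We claim that for all $i$ and $g$,
\begin{equation}\label{descents}
 |f_i(g)| = |g| \qquad \text{and} \qquad D(f_i(g)) \subseteq \varphi_i(D(g)) \cup \{z_i\}.
\end{equation}
We induct on the number of changes of index. If there are none, then $g_1 = 1$ and the claim follows from (b). Otherwise the inductive hypothesis applies to $f_j(g_1) = z_i f_j(g_2)$. It gives $|f_j(g_1)| = |g_1|$, and hence $z_i \in D(f_j(g_1)) \subseteq \{z_i,z_j\}$. By (a) we conclude that $D(f_j(g_1)) = \{z_i\}$. Thus the last expression in \eqref{recursion} is the $L'_I$-factorisation of $f_i(g)$, where $I$ is the block of $i$, and \eqref{descents} follows.

We now show by induction on $|h|$ that for each block $I$ and each $h \in W_{L'}$, at most two pairs $(i,g) \in I \times W_L$ satisfy $f_i(g) = h$. Let $h = h_0 h_1$ be the $L'_I$-factorisation. If $h_1 = 1$, then $g \in W_{L_i}$ and $\varphi_i(g) = h$, so there is at most one $g$ for each $i \in I$. If $h_1 \neq 1$, then $D(h_1) = \{z_i\}$ determines $i$, and $h_0 = \varphi_i(g_0)$ determines $g_0$. As $j$ determines $s$, the element $g$ is then determined by $(j,g_2)$. Here $j$ lies in the other block and $f_j(g_2) = z_i h_1$ is shorter than $h$, so there are at most two possibilities.
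\end{proof}
\end{prop}

To exclude coarse embeddings we use the van Kampen obstruction, following Bestvina, Kapovich and Kleiner \cite{BKK02}. The fact we need is that every continuous map from the simplicial cone over $K_{3,3}$ to $\R^3$ identifies points of two disjoint faces. This follows from the Borsuk--Ulam Theorem, because the deleted join of the cone is $S^1 * S^1 * S^0 = S^4$ (see \cite[Section 5.5]{Mat03}).

\begin{prop}\label{noembedding}
There is no coarse embedding $W_L \to W_{L'}$.
\begin{proof}
Let $\Sigma_L$ be the Davis complex of $W_L$. It is a square complex whose $1$-skeleton is the Cayley graph and whose vertex links are copies of $L$. We regard the six vertices and nine closed edges of $K$ as subgraphs of $L$, and call them \emph{cells}.

For each vertex $v$ of $K$, choose another vertex $v'$ of $K$ and let $A_v \subseteq \Sigma_L$ be the ray through $1, v, vv', vv'v, \dots$. For an edge $\sigma$ of $K$ from $v$ to $w$, choose a Hamiltonian cycle of $K$ through $\sigma$, and let $C$ be the corresponding induced cycle in $L$. Then $\Sigma_C \subseteq \Sigma_L$ is a plane which contains the properly embedded line $A_v \cup A_w$. Let $A_\sigma$ be the closed half-plane bounded by this line whose link at $1$ is $\sigma$.

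For a vertex $t$ of $C \setminus \sigma$, the wall of $\Sigma_C$ dual to the edge $[1,t]$ separates the elements $g$ with $t \in D(g)$ from the others. It is connected, misses $A_v \cup A_w$ and contains a point outside $A_\sigma$, so it misses $A_\sigma$. Hence $D(g) \subseteq \sigma$ for every cell $\sigma$ and every vertex $g$ of $A_\sigma$. For disjoint cells $\sigma$ and $\tau$ it follows that
\begin{equation}\label{diverge}
 d(g,h) = |g| + |h| \qquad \text{for all vertices } g \in A_\sigma \text{ and } h \in A_\tau.
\end{equation}
Parametrisations of the rays and half-planes combine to a proper map $c \colon K \times [0,\infty) \to \Sigma_L$ with $c(K \times \{0\}) = \{1\}$ and $c(\sigma \times [0,\infty)) = A_\sigma$ for each cell $\sigma$. By \eqref{diverge}, the distance from $A_\sigma$ to $c(\tau \times \{r\})$ tends to infinity with $r$ whenever $\sigma$ and $\tau$ are disjoint.

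Now extend the plane graph of which $L'$ is the subdivision to a triangulation of $S^2$, and subdivide barycentrically. This gives a flag triangulation $T$ of $S^2$ with $L'$ as a full subcomplex. The Davis complex $\Sigma_T$ is a CAT(0) piecewise linear $3$-manifold, so it is homeomorphic to $\R^3$ by Stone's theorem \cite{Sto76}. A coarse embedding $W_L \to W_{L'} \subseteq W_T$ would extend, by uniform contractibility, to a continuous map $\Phi \colon \Sigma_L \to \Sigma_T$ under which sufficiently distant points have distinct images. For large $r$, the map $\Phi c$ on the cone $(K \times [0,r])/(K \times \{0\})$ would then send disjoint faces to disjoint sets, a contradiction.
\end{proof}
\end{prop}

\begin{cor}\label{separating}
There are hyperbolic groups $\Gamma$ and $\Lambda$ of cohomological dimension $2$ which admit a regular map $\Gamma \to \Lambda$ but no coarse embedding $\Gamma \to \Lambda$.
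\begin{proof}
The graphs $L$ and $L'$ contain cycles and have girth at least $6$. So $W_L$ and $W_{L'}$ are hyperbolic by Moussong's criterion \cite[Chapter 12]{Dav08}, have $2$-dimensional Davis complexes and contain surface groups. Take torsion-free subgroups of finite index, and apply Propositions \ref{twotoone} and \ref{noembedding}.
\end{proof}
\end{cor}

\begin{rmk}
Corollary \ref{separating} shows that without its hypothesis on $D$, Theorem \ref{rigidity} would fail even if we only asked for a coarse embedding. The proof of Proposition \ref{noembedding} also excludes coarse embeddings into $W_T$, which is virtually a Poincar\'e duality group of dimension $3$. The hypothesis that the dimensions agree is therefore needed in the same strong sense.
\end{rmk}

\end{document}
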